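\documentclass[10pt]{article}

\usepackage{amssymb, amsthm, mathtools, microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{ceconjecture}{Calegari--Emerton Conjecture for $M$}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\gG}{\Gamma}
\newcommand{\tH}{\widetilde{H}}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
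\DeclareMathOperator{\SO}{SO}

\title{Joining geodesics in congruence towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
    The Calegari--Emerton Conjecture is a $p$-adic refinement of the Singer Conjecture.
    It predicts that the completed homology of a congruence tower vanishes above the middle dimension and has large codimension below it.
    We prove the conjecture, after inverting $p$, for arithmetic hyperbolic manifolds of simplest type, in every dimension and for every prime.
    We obtain the same vanishing, and the predicted codimension bounds, for the manifolds defined by quaternion algebras.
    The proof uses a join of orbits of closed geodesics that are independent mod $p$.
    It also shows that for manifolds of simplest type the integral conjecture is equivalent to sublinear growth of mod $p$ homology in odd dimensions.
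\end{abstract}

\section{Introduction}

Dodziuk showed that the $L^2$-cohomology of hyperbolic space is concentrated in the middle dimension \cite{d79}.
Together with L\"uck's approximation theorem \cite{l94}, this implies that in an exhausting tower of regular covers of a finite volume hyperbolic $n$-manifold, the $i$th rational Betti number grows sublinearly unless $i=n/2$.
The Singer Conjecture asks for the same concentration of $L^2$-Betti numbers for all closed aspherical manifolds.
Avramidi, Okun and Schreve have studied versions of it in which the $L^2$-Betti numbers are replaced by dimensions over other skew fields \cite{aos21,aos26}.
Here we consider a $p$-adic version, due to Calegari and Emerton.

Let $M=\gG\backslash\hh^n$ be an arithmetic hyperbolic manifold, $p$ a prime, and $M_j$ the principal congruence cover of $M$ of level $p^j$.
The \emph{completed homology} of $M$ is
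\[
\tH_i:=\varprojlim_j H_i(M_j;\Z_p).
\]
It is a finitely generated module over the Iwasawa algebra $\Lambda=\Z_p[[G]]$, where $G$ is a small open subgroup of the $p$-adic closure of $\gG$.
The ring $\Lambda$ has a skew field of fractions, and the normalized dimension of $\tH_i$ over it is the $i$th $L^2$-Betti number of $M$.
So $\tH_i$ is a torsion module for $i\ne n/2$.
The size of a torsion module $N$ is measured by
\[
\codim N:=\min\{a \mid \Ext^a_\Lambda(N,\Lambda)\ne 0\},
\]
which is infinite for $N=0$.
We use the same definition for modules over $\Lambda[1/p]$ and $\F_p[[G]]$.
Put $q=\lfloor n/2\rfloor$ and $l=n-2q$.
In our setting, \cite[Conjecture 1.5]{ce12} says the following.

\begin{ceconjecture}\leavevmode
    \begin{enumerate}
        \item $\tH_i=0$ for $i>q$.
        \item $\codim\tH_i>q+l-i$ for $i<q$.
        \item $\codim\tH_q=l$.
        \item $\tH_q$ has no $p$-torsion.
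    \end{enumerate}
\end{ceconjecture}

The conjecture is made for all arithmetic locally symmetric spaces, and most of the progress on it concerns Shimura varieties.
There, vanishing above the middle dimension was proved for large classes by Scholze \cite{s15} and by Hansen and Johansson \cite{hj23}, in general after inverting $p$ by Rodr\'iguez Camargo \cite{rc22}, and in general integrally by He \cite{h24}.
These proofs use $p$-adic algebraic geometry, which has no known counterpart for real hyperbolic manifolds of dimension greater than two.
For such manifolds, the rank computation above and Poincar\'e duality give part~1 when $n\le4$, see \cite{ce09,ce12}.
To our knowledge, part~1 was not known for any $n\ge5$, even after inverting $p$.

Recall that $M$ is of \emph{simplest type} if $\gG$ comes from a quadratic form over a totally real field.
Up to finite covers, this includes all arithmetic hyperbolic manifolds that are even-dimensional or noncompact.
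We prove parts 1--3 for these manifolds after inverting $p$, with a better bound in part~2.

\begin{theorem}\label{t:simplest}
    If $M$ is an arithmetic hyperbolic $n$-manifold of simplest type, then for every prime $p$:
    \begin{enumerate}
        \item $\tH_i[1/p]=0$ for $i>q$.
        \item $\codim\tH_i[1/p]\ge 2(n-2i)-1$ for $i<q$.
        \item $\codim\tH_q[1/p]=l$.
    \end{enumerate}
\end{theorem}

In odd dimensions there is a second family, defined by skew-Hermitian forms over quaternion algebras.
Our proof does not use totally geodesic hypersurfaces, so it applies to this family too.

\begin{theorem}\label{t:quaternion}
    Suppose $M$ is defined by a skew-Hermitian form over a quaternion algebra $B$.
    Then for every prime $p$, we have $\tH_i[1/p]=0$ for $i>q$ and $\codim\tH_i[1/p]\ge n-2i$ for $i\le q$.
    If $B$ splits at the primes above $p$, then all the conclusions of Theorem~\ref{t:simplest} hold.
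\end{theorem}

Note that $n-2i>q+l-i$ for $i<q$.
An arithmetic hyperbolic manifold of dimension $n\ge4$ is finitely covered by a member of one of the two families, unless it is a trialitarian $7$-manifold, see \cite{lm93}.
By transfer, vanishing and lower bounds on codimension over $\Lambda[1/p]$ descend along finite covers.
Thus parts 1 and 2 of the conjecture hold after inverting $p$ for all of these manifolds.

The vanishing has a consequence that does not mention Iwasawa algebras.

\begin{corollary}\label{c:divisible}
    Let $M$ be as in either theorem, $i>n/2$, and $s\ge1$.
    If $j$ is large enough, then every class in the image of $H_i(M_j;\Z)\to H_i(M;\Z)$ is divisible by $p^s$ modulo torsion.
\end{corollary}

We do not prove the integral conjecture: we have no control over the $p$-torsion in $\tH_i$.
However, we show that the only missing ingredient is the mod $p$ analogue of Dodziuk's theorem for congruence towers.

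\begin{theorem}\label{t:integral}
    Fix a prime $p$.
    The Calegari--Emerton Conjecture holds for all arithmetic hyperbolic manifolds of simplest type if and only if all the odd-dimensional ones satisfy
    \begin{equation}\label{e:growth}
        \lim_{j\to\infty}\frac{\dim H_i(M_j;\F_p)}{\deg(M_j\to M)}=0\quad\text{for all } i.
    \end{equation}
\end{theorem}

In dimension three, \eqref{e:growth} is the problem raised in \cite{ce11}, see also \cite{blls14}.

To bound $\tH_b$, we choose $b+1$ closed geodesics that are independent mod $p$ and take the join of their orbits.
The join is $(b-1)$-connected, so it carries all the homology in degree $b$.
Each of its simplices spans an odd-dimensional totally geodesic subspace, whose completed homology is torsion.
This gives one equation for the characteristic variety of $\tH_b$, in a set of variables determined by the geodesics mod $p$.
Different choices of geodesics give many independent equations, and duality converts the resulting codimension bound into vanishing.

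Several ingredients have precedents.
Davis and Okun \cite{do01} and Okun and Schreve \cite{os16} deduce vanishing of $L^2$-homology from its vanishing on odd-dimensional submanifolds.
Actions on highly connected complexes with acyclic stabilizers are used to bound homology growth in \cite{abfg25}.
Calegari and Emerton combine highly connected complexes with dimension estimates for Iwasawa modules in their stability theorem for $\mathrm{SL}_N$ \cite{ce16}, and the duality argument in Section~\ref{s:duality} is theirs \cite{ce12}.

\section{Geodesics and their spans}\label{s:spans}

\subsection{Arithmetic lattices}

Let $k$ be a totally real number field with a distinguished real place.
Let $B$ be either $k$ or a quaternion division algebra over $k$ that splits at all real places.
Put $(\epsilon,e)=(1,2)$ in the first case and $(\epsilon,e)=(-1,1)$ in the second.
For a matrix $A$ over $B$, let $A^*$ be its conjugate transpose, using the trivial involution on $k$ or the standard involution on $B$.

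Let $E=B^r$ be the right $B$-space of column vectors, with a nondegenerate form $h(x,y)=x^*Qy$, where $Q^*=\epsilon Q$.
Let $\bG$ be the identity component of its isometry group.
We assume that $\bG$ is $\SO(n,1)$, $n\ge2$, at the distinguished place, and is compact at the other real places.
Then $n+1=2r/e$.
A subspace $Z\subset E$ of rank $et$ determines a subspace $Z_\rr\subset\rr^{n,1}$ of dimension $2t$, by Morita equivalence if $B\ne k$.

Throughout, $\gG\subset\bG(k)$ is a torsion-free arithmetic subgroup lying in the identity component of $\SO(n,1)$, and $M=\gG\backslash\hh^n$.
The simplest type is the case $B=k$.
The form $h$ has no isotropic vectors, and $M$ is closed, unless $B=k=\Q$.
We do not need $\gG$ to be a congruence subgroup.
The adelic completed homology of \cite{ce12}, at any tame level, is a finite sum of the modules considered here.

A subscript $p$ will denote tensoring with $\Z_p$, and a bar will denote reduction mod $p$.
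Choose a maximal order $\cO\subset B$, scale $Q$ to have entries in $\cO$, and put
\[
L=\cO_p^r,\qquad \fa=\{A\in M_r(\cO_p)\mid A^*=-\epsilon A\}.
\]
The map $A\mapsto AQ$ identifies $\fa[1/p]$ with the Lie algebra of $\bG(k_p)$.
For $u\ge2$, the lattice $\fg=p^u\fa Q$ satisfies $[\fg,\fg]\subset p^2\fg$.
So $G=\exp\fg$ is an open uniform subgroup of $\bG(k_p)$, and it acts trivially on $L/p^2L$.
We identify $\fg/p\fg$ with $\bar\fa$, which embeds in $M_r(\bar\cO)$.

By strong approximation, the closure of $\gG$ in $\bG(k_p)$ is open, so it contains $G$ when $u$ is large.
Replacing $\gG$ by $\gG\cap G$ does not change the completed homology, and codimension does not depend on the choice of open subgroup.
We therefore assume that $\gG$ is a dense subgroup of $G$.
Then $\tH_i=H_i(\gG;\Lambda)$, where $\Lambda=\Z_p[[G]]$.

By a \emph{summand} we mean a free direct summand of the right $\bar\cO$-module $\bar L$.
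For a summand $W$, let $\bar\fa(W)\subset\bar\fa$ consist of the matrices whose columns lie in $W$.
Similarly, for a nondegenerate subspace $Z\subset E$, let $\fa_Z\subset\fa$ consist of the matrices whose columns lie in $Z_p$.
This is a direct summand of the $\Z_p$-module $\fa$.
A skew-adjoint map has image in $Z_p$ exactly when it kills $Z_p^\perp$.
Hence $G_Z:=\exp(p^u\fa_ZQ)$ is a uniform group, and it is the subgroup of $G$ that fixes $Z^\perp$ pointwise.

\subsection{Joins of geodesics}

\begin{definition}
    A subspace $Z\subset E$ of rank $et$, $t\ge1$, is \emph{odd} if $Z_\rr$ contains a negative vector and, in case $t=1$, $Z$ is anisotropic.
    An odd subspace of rank $e$ is a \emph{geodesic}.
\end{definition}

An odd subspace is nondegenerate, and it determines a copy of $\hh^{2t-1}$ in $\hh^n$.

\begin{lemma}\label{l:stabilizer}
    Let $Z$ be an odd subspace of rank $et$, with stabilizer $\gG_Z\subset\gG$.
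    Then $\gG_Z=\gG\cap G_Z$, and $\gG_Z$ preserves every subspace containing $Z$.
    It is the fundamental group of a circle if $t=1$, and of an arithmetic hyperbolic $(2t-1)$-manifold if $t>1$.
\end{lemma}
\begin{proof}
    The form on $Z^\perp$ is definite at every real place, so $\gG_Z$ acts on $Z^\perp$ through a finite group.
    The action on the lattice $L\cap Z_p^\perp$ is trivial mod $p^2$, and therefore trivial.
    This proves the first two claims.
    It also shows that $\gG_Z$ is an arithmetic subgroup of the isometry group of $Z$.
    That group is semisimple for $t>1$, and for $t=1$ its identity component is an anisotropic torus.
    So the last claim follows from the theorem of Borel and Harish-Chandra.
\end{proof}

\begin{lemma}\label{l:geodesic}
    For every summand $W$ of rank $e$, there is a geodesic spanned by vectors of $E\cap L$ that reduce to a basis of $W$.
\end{lemma}
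\begin{proof}
    Reducing to a given basis of $W$ is a nonempty open condition on $e$ vectors at $p$.
    Spanning a plane of signature $(1,1)$ is a nonempty open condition at the distinguished place.
    Anisotropy is automatic unless $B=k=\Q$.
    In that case we also require the two vectors to span an anisotropic plane over $\Q_\ell$, where $\ell\ne p$ is an odd prime at which $h$ is unimodular.
    This is again an open condition, and it is nonempty because $r\ge3$.
    Now apply weak approximation.
\end{proof}

\begin{proposition}\label{p:join}
    Let $W$ be a summand of rank $e(b+1)$.
    Then $\gG$ acts on a simplicial complex $P$ with the following properties.
    \begin{enumerate}
        \item The stabilizer of each simplex fixes it pointwise, and equals $\gG_Z$ for an odd subspace $Z$ with $\bar\fa_Z\subset\bar\fa(W)$.
        \item For every $\gG$-module $V$, the map $H_b^\gG(P;V)\to H_b(\gG;V)$ is surjective.
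    \end{enumerate}
\end{proposition}
\begin{proof}
    Write $W=W_0\oplus\dots\oplus W_b$ with each $W_i$ a summand of rank $e$, and let $Z_i$ be the geodesic given by Lemma~\ref{l:geodesic} for $W_i$.
    Regard the orbits $\gG Z_i$ as discrete sets, and form their join
    \[
    J=\gG Z_0*\dots*\gG Z_b.
    \]

    Consider a simplex $\{\gamma_iZ_i\}_{i\in I}$ of $J$, and let $Z$ be the span of its vertices.
    Since $\gG$ acts trivially on $\bar L$, each $\gamma_iZ_i$ is spanned by vectors of $L$ that reduce to a basis of $W_i$.
    By Nakayama's lemma, all these vectors together form a basis of a direct summand $L'$ of $L$.
    Hence $Z$ is an odd subspace of rank $e|I|$, and $Z_p\cap L=L'$.
    The matrices in $\fa_Z$ have columns in $L'$, so $\bar\fa_Z\subset\bar\fa(W)$.

    Let $P$ be the order complex of the poset of all these spans.
    By Lemma~\ref{l:stabilizer}, the stabilizer of a chain of spans is the stabilizer of its smallest member, and it fixes the chain.
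    This proves the first property.

    Taking spans defines a $\gG$-map from the barycentric subdivision of $J$ to $P$.
    So the map $H^\gG_b(J;V)\to H_b(\gG;V)$ factors through $H^\gG_b(P;V)$.
    It is surjective because $J$, a join of $b+1$ nonempty sets, is $(b-1)$-connected.
\end{proof}

\section{Completed homology of spans}\label{s:iwasawa}

We treat rational and mod $p$ coefficients together.
For a uniform group $H$, let $R_H=\Z_p[[H]][1/p]$ if $\F=\Q_p$, and $R_H=\F_p[[H]]$ if $\F=\F_p$.
We abbreviate $R=R_G$ and $\Omega=\F_p[[G]]$, and let $K$ be an algebraic closure of $\F_p$.

We will use the following standard properties of Iwasawa algebras.
\begin{itemize}
    \item (Symbols) \cite[Chapter 7]{ddms99}
    The rings $\Lambda$ and $\Omega$ are local noetherian domains.
    If $x_1,\dots,x_d$ is a basis of $\fg$, then each element of $\Omega$ is a unique power series in ordered monomials in the $\exp(x_i)-1$.
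    Taking the lowest degree part, called the \emph{symbol}, identifies the graded ring of $\Omega$ with the polynomial ring $\Sym\bar\fa$.
    In particular, extending a basis of $\fa_Z$ to one of $\fa$ shows that a nonzero element of $\F_p[[G_Z]]$ has a nonzero symbol in $\Sym\bar\fa_Z$.

    \item (Flatness) \cite[Lemma 4.5]{b66}
    If $H$ is a closed subgroup of $G$, then $\Z_p[[G]]$ is flat over $\Z_p[[H]]$, and likewise over $\F_p$.

    \item (Ranks) \cite{h79}, \cite[Section 2]{blls14}
    If $H$ is uniform, $X$ is a finite complex and $\pi_1X\to H$ is a homomorphism, then the rank of the $R_H$-module $H_i(X;R_H)$ is
    \[
    \lim_{j\to\infty}\frac{\dim_\F H_i(X;\F[H/H^{p^j}])}{[H:H^{p^j}]}.
    \]

    \item (Characteristic varieties) \cite[Chapter III]{lvo96}, \cite[Section 3]{v02}
    For a finitely generated $\Omega$-module $N$, the support of its associated graded module is a closed subset $\Ch N$ of the affine space $(\bar\fa\otimes K)^\vee$.
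    For a submodule $N'$ we have $\Ch N=\Ch N'\cup\Ch(N/N')$.
    The set $\Ch(\Omega/\Omega f)$ is the zero set of the symbol of $f$.
    Finally, $\codim N=\codim\Ch N$.
\end{itemize}

If $N$ is a finitely generated $\Lambda[1/p]$-module, choose a finitely generated $\Lambda$-submodule $N_0$ with $N=N_0[1/p]$, and put $\Ch N:=\Ch(N_0/pN_0)$.

\begin{lemma}\label{l:lattice}
    The set $\Ch N$ does not depend on $N_0$.
    For a submodule $N'$ we have $\Ch N=\Ch N'\cup\Ch(N/N')$.
    Moreover, $\codim N\ge\codim N_0\ge\codim\Ch N$.
\end{lemma}
\begin{proof}
    If $N_1$ is another choice, we can scale it so that $p^sN_0\subset N_1\subset N_0$.
    Then $N_1/pN_1$ is a subquotient of $N_0/p^{s+1}N_0$, which is an iterated extension of copies of $N_0/pN_0$.
    By symmetry, the first claim follows.
    For the second, use $N_0\cap N'$ and the image of $N_0$ in $N/N'$.
    These modules have no $p$-torsion, so their exact sequence stays exact mod $p$.
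    For the third, $\Ext^a_\Lambda(N_0,\Lambda)/p$ embeds in $\Ext^a_\Omega(N_0/pN_0,\Omega)$.
    So by Nakayama's lemma, $\Ext^a_\Lambda(N_0,\Lambda)=0$ for $a<\codim\Ch N$, and this vanishing persists after inverting $p$.
\end{proof}

\begin{definition}
    Let $W$ be a summand.
    A finitely generated $R$-module $N$ is \emph{$W$-small} if some nonzero polynomial in $\Sym\bar\fa(W)$ vanishes on $\Ch N$.
    An arbitrary $R$-module is $W$-small if all its finitely generated submodules are.
\end{definition}

The ring $R$ is noetherian, and a product of nonzero polynomials is nonzero.
Therefore, $W$-smallness passes to submodules, quotients, extensions and arbitrary direct sums.

We say that \emph{odd subspaces are acyclic over $\F$} if $H_*(\gG_Z;R_{G_Z})$ is a torsion $R_{G_Z}$-module for every odd subspace $Z\subset E$.

\begin{lemma}\label{l:acyclic}
    Odd subspaces are acyclic over $\Q_p$.
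\end{lemma}
\begin{proof}
    By Lemma~\ref{l:stabilizer}, $\gG_Z$ has a finite classifying space and injects into $G_Z$.
    The rank formula and L\"uck's approximation theorem \cite{l94} show that the rank of $H_i(\gG_Z;R_{G_Z})$ is the $i$th $L^2$-Betti number of $\gG_Z$.
    These numbers vanish for a circle.
    They also vanish for an odd-dimensional finite volume hyperbolic manifold, by \cite{d79}, together with \cite{cg85} in the noncompact case.
\end{proof}

\begin{theorem}\label{t:small}
    Suppose odd subspaces are acyclic over $\F$.
    Then $H_b(\gG;R)$ is $W$-small for every summand $W$ of rank $e(b+1)$.
\end{theorem}
\begin{proof}
    Let $P$ be the complex from Proposition~\ref{p:join}, and let $\gG_Z$ be the stabilizer of a simplex.
    By flatness,
    \[
    H_i(\gG_Z;R)=R\otimes_{R_{G_Z}}H_i(\gG_Z;R_{G_Z}).
    \]
    The second factor is finitely generated and torsion.
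    So $H_i(\gG_Z;R)$ is a quotient of a finite sum of modules $R/Rf$ with $0\ne f\in R_{G_Z}$.
    If $\F=\Q_p$, we scale $f$ by a power of $p$ so that it is integral and nonzero mod $p$.
    In either case, $\Ch(R/Rf)$ lies in the zero set of the symbol of $\bar f$.
    This symbol is a nonzero element of $\Sym\bar\fa_Z\subset\Sym\bar\fa(W)$.
    Hence $H_i(\gG_Z;R)$ is $W$-small for every $i$.

    The first page of the equivariant homology spectral sequence of $P$ consists of direct sums of such modules.
    Therefore $H^\gG_b(P;R)$ is $W$-small, and so is its quotient $H_b(\gG;R)$.
\end{proof}

\section{Linear spaces of matrices}\label{s:matrices}

Next we count how many independent equations Theorem~\ref{t:small} provides.
An element of $\bar\fa\otimes K$ is an $r\times r$ matrix with entries in the $K$-vector space $\bar\cO\otimes K$.
Since $A^*=-\epsilon A$, its $j$th row vanishes exactly when its $j$th column does.
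Let $T$ be the set of row vectors of length $r$ with one or two entries equal to $1$ and the remaining entries $0$.

\begin{lemma}\label{l:pair}
    If $\alpha,\beta\in\bar\fa\otimes K$ are linearly independent over $K$, then for some $f\in T$ the rows $f\alpha$ and $f\beta$ are linearly independent over $K$.
\end{lemma}
\begin{proof}
    Suppose not, and regard $\alpha$ and $\beta$ as $K$-linear maps on $K^r$.
    The map $f\mapsto f\alpha\wedge f\beta$ is homogeneous quadratic and vanishes on $T$, so all its coefficients vanish.
    Thus $f\alpha$ and $f\beta$ are dependent for every $f\in K^r$.

    If $f\alpha\ne0$, write $f\beta=c(f)\,f\alpha$.
    When $f\alpha$ and $f'\alpha$ are independent, evaluating at $f+f'$ gives $c(f)=c(f')$.
    So if $\alpha$ had rank at least two, $c$ would be constant and $\beta$ would be a multiple of $\alpha$.
    Hence $\alpha$ has rank one, and by symmetry so does $\beta$.
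    Evaluating at a vector outside both kernels shows that they have the same image, say $Kw$.

    Choose $j$ with $w_j\ne0$.
    Some nontrivial combination of $\alpha$ and $\beta$ has zero $j$th row, and therefore zero $j$th column.
    All its rows are multiples of $w$, so it is zero, which is a contradiction.
\end{proof}

\begin{lemma}\label{l:count}
    Let $1\le t\le r$.
    Suppose a subspace $U\subset\bar\fa\otimes K$ meets $\bar\fa(W)\otimes K$ nontrivially for every summand $W$ of rank $t$.
    Then $\dim U\ge2(r-t)+1$.
\end{lemma}
\begin{proof}
    We induct on $r$, the case $r=t$ being clear.
    Let $r>t$.
    For $f\in T$, the kernel of $f$ on $\bar L$ is a summand of rank $r-1$, and
    \[
    U_f:=\{A\in U\mid fA=0\}=U\cap\bigl(\bar\fa(\ker f)\otimes K\bigr).
    \]
    A change of basis $A\mapsto gAg^*$ with $g\in \mathrm{GL}_r(\Z)$ identifies $\bar\fa(\ker f)$ with the analogue of $\bar\fa$ for matrices of size $r-1$.
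    So by induction, $\dim U_f\ge2(r-1-t)+1\ge1$ for all $f\in T$.
    Since $U\ne0$, some $U_f$ is a proper subspace of $U$, and hence $\dim U\ge2$.
    Lemma~\ref{l:pair} now gives $f\in T$ with $\dim U\ge\dim U_f+2$.
\end{proof}

Call $p$ \emph{split} if $B=k$ or if $B$ splits at all primes above $p$.

\begin{corollary}\label{c:codim}
    Let $2b<n$, and let $N$ be a finitely generated $R$-module that is $W$-small for every summand $W$ of rank $e(b+1)$.
    Then $\codim\Ch N\ge n-2b$.
    If $p$ is split, then $\codim\Ch N\ge2(n-2b)-1$.
\end{corollary}
\begin{proof}
    Let $X$ be an irreducible component of $\Ch N$, and $x$ a smooth point of $X$.
    Let $U\subset\bar\fa\otimes K$ be the annihilator of the tangent space $T_xX$, so that $\dim U=\codim X$.
    For each $W$ of rank $e(b+1)$, the linear projection $X\to(\bar\fa(W)\otimes K)^\vee$ is not dominant.
    Hence its differential at $x$ is not surjective, which means that $U$ meets $\bar\fa(W)\otimes K$ nontrivially.

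    Apply Lemma~\ref{l:count}.
    If $B=k$, then $r=n+1$ and $t=2b+2$, which gives $\dim U\ge2(n-2b)-1\ge n-2b$.
    If $B\ne k$, then $r=(n+1)/2$ and $t=b+1$, which gives $\dim U\ge n-2b$.

    Finally, suppose $B\ne k$ and $p$ is split, so that $\cO_p\cong M_2(\cO_{k,p})$.
    Let $S$ be the block diagonal matrix with $r$ blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
    The map $A\mapsto AS$ identifies $\fa$ with the skew-symmetric matrices of size $n+1$ over $\cO_{k,p}$, and it preserves column spaces.
    Summands of rank $b+1$ over $\bar\cO$ correspond to summands of rank $2b+2$ over $\bar\cO_k$.
    So the count for $B=k$ applies.
\end{proof}

\section{Vanishing above the middle dimension}\label{s:duality}

Let $M^c$ be the compact core of $M$, and write
\[
H_i=H_i(M^c;R)=H_i(\gG;R),\qquad H_i^{\mathrm{rel}}=H_i(M^c,\partial M^c;R).
\]
For $\F=\Q_p$ we have $H_i=\tH_i[1/p]$.

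\begin{lemma}\label{l:cusps}
    The map $H_i\to H_i^{\mathrm{rel}}$ is injective for $i\ge1$.
    If $M$ is not closed, then $H_1^{\mathrm{rel}}\ne0$.
\end{lemma}
\begin{proof}
    We can assume that $M$ is not closed, so $k=B=\Q$.
    Since $\gG$ acts trivially on $L/p^2L$, each cusp group is unipotent.
    It is isomorphic to $\Z^{n-1}$, and its closure $C\subset G$ is isomorphic to $\Z_p^{n-1}$.
    Its homology with coefficients in $R_C$ is computed by the Koszul complex of a regular sequence.
    By flatness, $H_i(\partial M^c;R)=0$ for $i\ge1$, which gives the first claim.
    Since $C$ has infinite index in $G$, the space $H_0(\partial M^c;R)$ is infinite-dimensional over $\F$.
    On the other hand $H_0=\F$, since $\gG$ is dense in $G$.
    This gives the second claim.
\end{proof}

\begin{lemma}\label{l:duality}
    If $b+\codim H_b>n-c$ for all $b$, then $H_i^{\mathrm{rel}}=0$ for all $i\ge c$.
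\end{lemma}
\begin{proof}
    The universal coefficient spectral sequence
    \[
    \Ext^a_R(H_b,R)\Longrightarrow H^{a+b}(M^c;R)
    \]
    shows that $H^j(M^c;R)=0$ for $j\le n-c$.
    Since $M$ is oriented, Poincar\'e--Lefschetz duality identifies this group with $H^{\mathrm{rel}}_{n-j}$.
\end{proof}

\begin{theorem}\label{t:main}
    Suppose odd subspaces are acyclic over $\F$.
    Then:
    \begin{enumerate}
        \item $H_i=0$ for $i>q$.
        \item If $2i<n$, then $\codim H_i\ge n-2i$, and $\codim H_i\ge2(n-2i)-1$ if $p$ is split.
        \item If $p$ is split, then $\codim H_q=l$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    The second claim follows from Theorem~\ref{t:small}, Corollary~\ref{c:codim} and Lemma~\ref{l:lattice}.
    It implies that $b+\codim H_b\ge n/2$ for all $b$.
    Since $n/2>n-q-1$, Lemma~\ref{l:duality} applies with $c=q+1$, and the first claim follows from Lemma~\ref{l:cusps}.

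    It remains to prove the third claim.
    If $n$ is even, then all $H_i$ with $i\ne q$ are torsion.
    So $H_q$ has rank $|\chi(M)|\ne0$, and its codimension is zero.

    Let $n=2q+1$.
    We know that $\codim H_q\ge1$, so suppose that $\codim H_q\ge2$.
    Let $c$ be the largest degree with $H_c\ne0$, so that $0\le c\le q$.
    We check the hypothesis of Lemma~\ref{l:duality}.
    For $b>c$ there is nothing to check.
    For $b=c=q$, we have $b+\codim H_b\ge q+2>n-c$.
    For $b\le c$ with $b<q$, we have
    \[
    b+\codim H_b\ge(n-b)+(n-2b-1)>n-c.
    \]
    Hence $H_i^{\mathrm{rel}}=0$ for all $i\ge c$.
    If $M$ is closed, this contradicts $H_c\ne0$.
    Otherwise it contradicts the first claim of Lemma~\ref{l:cusps} when $c\ge1$, and the second when $c=0$.
\end{proof}

By Lemma~\ref{l:acyclic}, the hypothesis of Theorem~\ref{t:main} holds for $\F=\Q_p$.
This proves Theorems~\ref{t:simplest} and \ref{t:quaternion}.

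\begin{proof}[Proof of Corollary~\ref{c:divisible}]
    Let $F$ be the quotient of $H_i(M;\Z_p)$ by its torsion, and $F_j$ the image of $H_i(M_j;\Z_p)$ in $F$.
    By compactness, $\bigcap_jF_j$ is the image of $\tH_i$.
    This image is zero, since $\tH_i[1/p]=0$.
    Thus the $F_j$ are nested closed subgroups of the compact group $F$ with trivial intersection, and they eventually lie in the open subgroup $p^sF$.
\end{proof}

\section{Integral coefficients}

We now apply Theorem~\ref{t:main} with $\F=\F_p$.

\begin{proof}[Proof of Theorem~\ref{t:integral}]
    By the rank formula, \eqref{e:growth} says that the modules $H_i(\gG;\Omega)$ are torsion.
    We will use the exact sequence
    \begin{equation}\label{e:bockstein}
        0\to\tH_i/p\tH_i\to H_i(\gG;\Omega)\to\tH_{i-1}[p]\to0.
    \end{equation}

    Suppose the conjecture holds for $M$, and $n$ is odd.
    Then \eqref{e:bockstein} gives $H_i(\gG;\Omega)=0$ for $i>q$.
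    The boundary of $M^c$ is acyclic over the skew field of fractions of $\Omega$.
    So by duality, the ranks in degrees $i$ and $n-i$ agree, and therefore all the ranks vanish.

    Conversely, suppose \eqref{e:growth} holds for all odd-dimensional manifolds of simplest type, and let $M$ be of simplest type.
    By Lemma~\ref{l:stabilizer}, odd subspaces are acyclic over $\F_p$; for geodesics this is automatic.
    Theorem~\ref{t:main} gives $H_i(\gG;\Omega)=0$ for $i>q$.
    By \eqref{e:bockstein} and Nakayama's lemma, $\tH_i=0$ for $i>q$ and $\tH_q$ has no $p$-torsion.
    These are parts 1 and 4 of the conjecture.
    Part~3 follows from Theorem~\ref{t:simplest}, since $\tH_q$ is torsion when $n$ is odd and has positive rank when $n$ is even.

    For part~2, let $i<q$, $N=\tH_i$ and $c=2(n-2i)-1$.
    By \eqref{e:bockstein} and Theorem~\ref{t:main}, the set $\Ch(N/pN)$ has codimension at least $c$.
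    Let $N'$ be the $p$-power torsion submodule of $N$.
    Lemma~\ref{l:lattice} gives $\codim(N/N')\ge c$.
    The module $N'$ embeds in some $N/p^sN$, so it is an iterated extension of subquotients of $N/pN$.
    For an $\Omega$-module $N''$ we have $\Ext^a_\Lambda(N'',\Lambda)\cong\Ext^{a-1}_\Omega(N'',\Omega)$, so $\codim N'>c$.
    Hence $\codim N\ge c>q+l-i$.
\end{proof}

\begin{remark}
    In a fixed degree $b<n/2$, the codimension grows at least quadratically with $n$.
    Let $B=k$, and let $U$ be as in the proof of Corollary~\ref{c:codim}.
    Choose $\dim U$ linear functionals that are independent on $U$, each depending on a single matrix entry.
    The entries used are the edges of a graph on $n+1$ vertices.
    Since $U$ meets $\bar\fa(W)\otimes K$ for every coordinate summand $W$ of rank $2b+2$, any $2b+2$ vertices span an edge.
    Tur\'an's theorem then gives
    \[
    \codim\tH_b[1/p]\ge\frac{(n+1)(n-2b)}{4b+2}.
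    \]
    For $b=0$ and $k=\Q$ the right side is $\dim G$, and equality holds.
\end{remark}

\begin{remark}
    Apart from the $p$-torsion, two cases are left open.
    The first is the trialitarian lattices, for which we do not know enough rational subspaces to build the join.
    The second is the exact codimension of $\tH_q[1/p]$ when $B$ ramifies above $p$.
    There we have shown that it is at least one, but not that it equals one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{abfg25}
M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{aos21}
G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021), 711--723.

\bibitem{aos26}
G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Reflections on branched covers} (2026), arXiv:2610.02723.

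\bibitem{blls14}
N.~Bergeron, P.~Linnell, W.~L\"uck, and R.~Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. \textbf{8} (2014), 311--329.

\bibitem{b66}
A.~Brumer, \emph{Pseudocompact algebras, profinite groups and class formations}, J. Algebra \textbf{4} (1966), 442--470.

\bibitem{ce09}
F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem{ce11}
F.~Calegari and M.~Emerton, \emph{Mod-$p$ cohomology and $p$-adic analytic towers of $3$-manifolds}, Groups Geom. Dyn. \textbf{5} (2011), 355--366.

\bibitem{ce12}
F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, Non-abelian fundamental groups and Iwasawa theory, London Math. Soc. Lecture Note Ser. 393, Cambridge Univ. Press, 2012, 239--257.

\bibitem{ce16}
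F.~Calegari and M.~Emerton, \emph{Homological stability for completed homology}, Math. Ann. \textbf{364} (2016), 1025--1041.

\bibitem{cg85}
J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985), 1--34.

\bibitem{do01}
M.~W. Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. \textbf{5} (2001), 7--74.

\bibitem{ddms99}
J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann, and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{d79}
J.~Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{77} (1979), 395--400.

\bibitem{hj23}
D.~Hansen and C.~Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, J. Lond. Math. Soc. \textbf{108} (2023), 1954--2000.

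\bibitem{h79}
M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979), 177--245; correction, ibid. \textbf{121} (2000), 105--108.

\bibitem{h24}
T.~He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties} (2024), arXiv:2407.14488.

\bibitem{lvo96}
H.~Li and F.~Van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem{lm93}
J.-S. Li and J.~J. Millson, \emph{On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group}, Duke Math. J. \textbf{71} (1993), 365--401.

\bibitem{l94}
W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{os16}
B.~Okun and K.~Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies}, Algebr. Geom. Topol. \textbf{16} (2016), 2549--2569.

\bibitem{rc22}
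J.~E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology} (2022), arXiv:2209.01057.

\bibitem{s15}
P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015), 945--1066.

\bibitem{v02}
O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002), 271--311.

\end{thebibliography}
\end{document}
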